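\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\vac}{\mathbf{1}}
\newcommand{\Fr}{\mathrm{Fr}}
\newcommand{\Mb}{\overline{M}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\cut}{cut}

\title[Realization of unitary ribbon fusion categories]{Realization of all unitary ribbon fusion categories by modules for vertex operator algebras}
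\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cC$ be a unitary ribbon fusion category, for example a unitary modular tensor category. We construct a simple self-contragredient vertex operator algebra $V$ of CFT type, with any prescribed central charge, and a full subcategory of its grading-restricted modules whose Huang--Lepowsky--Zhang tensor structure is ribbon equivalent to $\cC$. This solves the reconstruction problem for unitary categories when $V$ is not required to be strongly rational. In particular, every unitary fusion category arises from a conformal inclusion of simple vertex operator algebras. The correlation functions of $V$ are built inductively from an $L^2$ extension theorem on $\Mb_{0,n}$. A family of nef divisors with logarithmically growing coefficients allows the induction to keep every weight space finite dimensional.
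\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A ribbon fusion category over $\CC$ is a semisimple rigid braided tensor category with a compatible twist, a simple unit object, and finitely many simple objects up to isomorphism. It is unitary if it is a $C^*$-tensor category with unitary braiding and its canonical twist. Unitary modular tensor categories are the main examples. They come from finite groups and quantum groups, and also from subfactors, some of which have no known relation to Lie theory.

Vertex operator algebras produce such categories through the tensor product theory of Huang, Lepowsky, and Zhang \cite{HLZ}, which applies to suitable full subcategories of modules. Huang proved that the modules of a strongly rational vertex operator algebra form a modular tensor category \cite{Hu2}. McRae recently proved rigidity for all simple $\ZZ_{\geq0}$-graded self-contragredient $C_2$-cofinite algebras. He also obtained ribbon categories of modules for a large class of algebras that are not $C_2$-cofinite \cite{McR}.

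This paper concerns the converse, known as the \emph{reconstruction problem}: which categories arise in this way? It is conjectured that every unitary modular tensor category comes from a strongly rational vertex operator algebra (see \cite{EG1}). Progress has been made one family at a time. Lattices realize the pointed categories, and affine Lie algebras realize the standard quantum group categories. Evans and Gannon treated twisted doubles of finite groups \cite{EG1}, using an orbifold conjecture since proved by Riesen \cite{Ri}, and doubles of Tambara--Yamagami categories \cite{EG2}. See \cite{DJX} for recent work on the Haagerup case and \cite{DLRW} for reverse categories. To our knowledge, no earlier construction starts from an arbitrary category, even if the algebra is allowed to be irrational.

\subsection{Main results}

We give such a construction. The main result is Theorem \ref{thm:main} below:

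\begin{thm}\label{thm:intro}
Let $\cC$ be a unitary ribbon fusion category with simple objects $X_i$, $i\in I$, and let $c\in\CC$. There is a simple self-contragredient vertex operator algebra
\[
V=\CC\vac\oplus V_{(2)}\oplus V_{(3)}\oplus\cdots,\qquad \dim V_{(n)}<\infty,
\]
of central charge $c$, with pairwise non-isomorphic simple grading-restricted modules $M_i$, $i\in I$, such that the following holds. The full subcategory $\cM$ of finite direct sums of the $M_i$ admits the braided tensor category structure of \cite{HLZ}, with unit object $V$, and $X_i\mapsto M_i$ extends to a ribbon equivalence $\cC\simeq\cM$.
\end{thm}

The tensor structure on $\cM$ is the intrinsic one. It is defined by \emph{all} intertwining operators among the $M_i$.

The category $\cC$ determines unitary local systems on the moduli spaces of pointed spheres. We look for correlation functions with values in these local systems. An $n$-point function must have prescribed expansions along the boundary of $\Mb_{0,n}$, given by functions with fewer points. So we can try to construct the functions by induction, solving a Cousin problem at each step. This idea goes back to Roitman \cite{Ro}, who used it for rational functions to realize commutative algebras as Griess algebras.

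The difficulty is finite dimensionality. Suppose we prescribe the expansions only up to a fixed conformal weight. Then larger and larger clusters of fields can keep producing new states of the next weight. To prevent this, we must prescribe more terms for larger clusters. But we cannot prescribe too many, since the Cousin problem then becomes obstructed.

The solution is to give a field of weight $h$ the \emph{size} $e^{h-d}-1$, for a constant $d$. In a channel separating two clusters, we prescribe the contribution of every state whose size is less than the total size of each cluster. The number of prescribed terms thus grows like a logarithm. We show in Section \ref{sec:ext} that this is slow enough for an $L^2$ vanishing theorem to apply, uniformly in the number of points. In Section \ref{sec:con} we show that it is fast enough to complete one weight space after another. In Section \ref{sec:voa} we assemble $V$, and we use the extension theorem a second time to rule out extra intertwining operators.

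\subsection{Application to fusion categories and subfactors}

Jones asked whether all subfactors come from conformal field theory \cite{Jo}. Applying Theorem \ref{thm:intro} to Drinfeld centers answers an algebraic version of this question for subfactors of finite depth (Corollary \ref{cor:fusion} below):

\begin{cor}
For every unitary fusion category $\cD$ there is a conformal inclusion $V\subseteq A$ of simple vertex operator algebras, with $V$ and $\cM$ as in Theorem \ref{thm:intro}, such that $\cD$ is tensor equivalent to the category of not necessarily local $A$-modules in $\cM$.
\end{cor}

\subsection{Scope and methodology}

Theorem \ref{thm:intro} falls short of the strongly rational form of the reconstruction conjecture, which remains open. Our algebras are not $C_2$-cofinite. We do not classify their modules outside $\cM$, and we do not claim that $V$ is unitary or that the $M_i$ are $C_1$-cofinite. As usual in \cite{HLZ}, tensor products are defined by a universal property within the chosen category $\cM$. The theorem is analogous to Popa's realization of every standard invariant by a subfactor that need not be hyperfinite \cite{Po}.

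Besides Roitman's induction, we use the passage from correlation functions to vertex algebras in \cite{GG,Hu1} and Fedorchuk's use of cyclic orders to prove positivity of divisors \cite{Fe}. The paper was written by an AI system and has not been machine checked.

\section{A criterion for extending conformal blocks}\label{sec:ext}

Fix $\cC$, with $X_0=\vac$ and $X_{i^*}\cong X_i^*$. The twists $\theta_i$ are roots of unity by Vafa's theorem. Also fix an integer $d\geq3$. Until Theorem \ref{thm:main}, we assume that $c$ is transcendental.

Let $K_n$ be the space of configurations of $n$ \emph{legs} on $\PP^1$. These are distinct points $z_j$, each with a M\"obius local coordinate $\zeta_j$. Let $S\sqcup S'$ be a partition of $\{1,\dots,n\}$. Two spheres with legs $S\cup\{\bullet\}$ and $\{\circ\}\cup S'$ can be sewn by the relation $\zeta_\bullet\zeta_\circ=t$, which gives a configuration in $K_n$ for small $t\neq0$.

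We use the genus-zero modular functor of $\cC$ \cite[Chapters 5 and 6]{BK}. It consists of $\mathrm{PSL}_2(\CC)$-equivariant local systems $\cB_{i_1\dots i_n}$ on $K_n$ with fibers $\Hom(X_{i_1}\otimes\cdots\otimes X_{i_n},\vac)$, whose monodromy is given by the braiding and twist. They are compatible with permuting legs and with forgetting legs labeled $0$. Under sewing they decompose, associatively, as $\bigoplus_k\cB_{i_Sk^*}\boxtimes\cB_{ki_{S'}}$, and the monodromy in $t$ on the $k$th summand is $\theta_k$. These data determine $\cC$ as a ribbon category. Since $\cC$ is unitary, each local system has a flat Hermitian metric.

A \emph{color} is either the vacuum color $o=(0,0)$ or a pair $\kappa=(h,i)$ with $h>d$ and $e^{2\pi\sqrt{-1}h}=\theta_i$. We call $h=h(\kappa)\in\QQ$ its \emph{weight} and $i$ its \emph{type}, and we set $\kappa^*=(h,i^*)$. Let $L_\kappa$ be the simple Virasoro module of central charge $c$ and lowest weight $h$. By the Kac determinant formula, $L_\kappa$ is a Verma module for $\kappa\neq o$, and $L_o$ is the universal vacuum module.

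A \emph{block} with colors $\kappa_j=(h_j,i_j)$ is a $\mathrm{PSL}_2(\CC)$-invariant linear map of sheaves $F:\cB_{i_1\dots i_n}\to\mathcal O_{K_n}$ with two properties. It does not depend on the legs colored $o$. It depends on any other leg only through $z_j$ and the tangent vector $\partial/\partial\zeta_j$ there, and it is homogeneous of degree $h_j$ in this vector.

We recall the standard facts on Virasoro conformal blocks that we need \cite{BPZ,TUY,FBZ}. A block extends uniquely to a multilinear function of vectors $v_j\in L_{\kappa_j}$ satisfying the Virasoro Ward identities. If $F'$ and $F''$ have legs colored $\lambda^*$ and $\lambda$, then the \emph{sewn series}
\[
(F'\otimes F'')^\#=\sum_v t^{\mathrm{wt}\,v}\,F'(\dots,v^\vee)\,F''(v,\dots),
\]
summed over dual homogeneous bases of $L_\lambda$, formally satisfies the identities of a block on the sewn sphere. Sewings along different pairs of legs commute.

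Blocks with $n\geq3$ non-vacuum legs are the holomorphic sections of a vector bundle $E$ on $M_{0,n}$. The boundary divisors $D_S=D_{S'}$ of $\Mb_{0,n}$ correspond to partitions with $|S|,|S'|\geq2$, and $t$ is a local equation of $D_S$. A block has a Laurent expansion in fractional powers of $t$, whose exponents we call its \emph{exponents along $D_S$}. It is \emph{moderate} if its exponents along every $D_S$ are bounded below.

Suppose the least exponent along $D_S$ of a moderate block is $h>d$. The coefficient of $t^h$ is a moderate block in each group of variables, of weight $h$ at the two new legs. By the K\"unneth formula, it is a finite sum of products $F'\otimes F''$. Subtracting the sewn series raises the least exponent, and we can repeat this with the resulting formal series. We call $F$ \emph{admissible} if along every $D_S$ it has an expansion
\begin{equation}\label{eq:exp}
F=\sum_{\text{colors }\lambda}F_{S,\lambda}^\#,
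\end{equation}
where $F_{S,\lambda}$ is a finite sum of products of moderate blocks with colors $(\kappa_S,\lambda^*)$ and $(\lambda,\kappa_{S'})$. By the preceding argument, this is a condition only on the terms with exponent at most $d$. Let $\cF(\kappa_1,\dots,\kappa_n)$ be the space of admissible blocks.

Vacuum legs do not change $\cF$. We have $\cF(\emptyset)=\CC$ and $\cF(\kappa)=0$ for $\kappa\neq o$. The space $\cF(\kappa,\lambda)$ is a line if $\lambda=\kappa^*$ and is zero otherwise. We fix bases of these lines and normalize sewing so that sewing with a basis vector is the identity. Then \eqref{eq:exp} also holds when $S$ or $S'$ has at most one non-vacuum leg, with a single term given by Taylor's formula.

\begin{lem}\label{lem:coop}
The spaces $\cF$ are finite dimensional. The coefficients $F_{S,\lambda}$ are unique and lie in $\cF(\kappa_S,\lambda^*)\otimes\cF(\lambda,\kappa_{S'})$. If $D_S$ and $D_T$ are distinct divisors that meet, then $(F_{S,\lambda})_{T,\mu}=(F_{T,\mu})_{S,\lambda}$.
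\end{lem}

\begin{proof}
Admissible blocks have non-negative exponents, so they are sections of a fixed locally free extension of $E$ to $\Mb_{0,n}$. Uniqueness follows by comparing lowest terms.

We show by induction on $h$ that the $F_{S,\lambda}$ with $h(\lambda)=h$ have an expansion \eqref{eq:exp} along $D_T$. Let $H=F-\sum_{h(\lambda)<h}F^\#_{S,\lambda}$. By induction, and because sewings commute, $H$ is a sum over colors $\mu$ of series $H_\mu^\#$ sewn along $T$, where each $H_\mu$ is a formal series in the parameter $t_S$. Since $H=O(t_S^h)$, comparing lowest powers of $t_T$ shows successively that each $H_\mu$ is $O(t_S^h)$. The coefficient of $t_S^h$ gives the required expansion.

Both iterated expansions now express $F$ as a sum of doubly sewn series. Such an expression is unique, again by comparing lowest terms.
\end{proof}

Let $\psi_j$ be the cotangent line classes on $\Mb_{0,n}$. They are nef. Set $\psi=\sum\psi_j$ and $\delta=\sum D_S$. The canonical class is $K=\psi-2\delta$, and $\psi-\delta$ is ample \cite{KT}.

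\begin{thm}\label{thm:ext}
Let $\kappa_1,\dots,\kappa_n$ be non-vacuum colors with $n\geq4$. Let $m_S=m_{S'}>d$ be real numbers such that
\begin{equation}\label{eq:class}
\sum_j(h_j-1)\psi_j-\sum_S(m_S-1)D_S
\end{equation}
is ample. Suppose we are given $F_{S,\lambda}\in\cF(\kappa_S,\lambda^*)\otimes\cF(\lambda,\kappa_{S'})$ for each divisor $D_S$ and each color $\lambda$ with $h(\lambda)<m_S$. Assume that $(F_{S,\lambda})_{T,\mu}=(F_{T,\mu})_{S,\lambda}$ whenever $D_S\neq D_T$ meet, $h(\lambda)<m_S$, and $h(\mu)<m_T$. Then some $F\in\cF(\kappa_1,\dots,\kappa_n)$ has these coefficients.
\end{thm}

\begin{proof}
Let $P_S$ be the part of $\sum_\lambda F^\#_{S,\lambda}$ with exponents less than $m_S$. Near a point of $\Mb_{0,n}$, use the sewing parameters $t_S$ of the divisors through that point as part of a coordinate system. Each $P_S$ is a finite sum of powers of $t_S$ whose coefficients are convergent series in the other coordinates. The terms of $P_S$ and $P_T$ with exponents less than both $m_S$ and $m_T$ agree, since they come from the same doubly sewn series. So the sum of all monomials occurring in at least one $P_S$, each counted once, is a local section of $E$ with the prescribed expansions. We obtain a finite open cover of $\Mb_{0,n}$ and local solutions $F_\alpha$ whose differences have exponents at least $m_S$ along each $D_S$.

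Choose smooth metrics on the cotangent lines, on $K$, and on the bundles $\mathcal O(D_S)$. Evaluating a block on unit tangent vectors and using the flat metric of $\cB$ gives a metric on $E$, with curvature $\sum h_jc_1(\psi_j)\otimes\mathrm{Id}$. Multiply its squared norm by $\prod\|t_S\|^{-2(m_S+1-\eta)}$, where $\|t_S\|$ is the norm of the canonical section of $\mathcal O(D_S)$. The possible exponents form a discrete set. So for small $\eta>0$, a holomorphic section of $E$ is locally square integrable on $\Mb_{0,n}$ if and only if its exponents along each $D_S$ are at least $m_S$.

The curvature of $E\otimes K^{-1}$ on $M_{0,n}$ is now $\omega\otimes\mathrm{Id}$, where $\omega$ is a smooth form on $\Mb_{0,n}$ representing \eqref{eq:class} plus $\eta\delta$. For small $\eta$ this class is ample, so we may choose the metrics to make $\omega$ a K\"ahler form. The variety $M_{0,n}$ is affine and hence carries a complete K\"ahler metric. Thus by \cite[Th\'eor\`eme 4.1]{De}, every $\bar\partial$-closed square integrable $E$-valued $(0,1)$-form on $M_{0,n}$ equals $\bar\partial v$ for a square integrable section $v$.

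Apply this to $\bar\partial\sum\chi_\alpha F_\alpha$, where $\{\chi_\alpha\}$ is a partition of unity. This form is square integrable because the differences of the $F_\alpha$ are. Then $F=\sum\chi_\alpha F_\alpha-v$ is holomorphic, and each $F-F_\alpha$ is locally square integrable. So $F$ has the prescribed expansions, and it is admissible because $m_S>d$.
\end{proof}

To apply the theorem, we need ample classes whose coefficients grow with the size of a cluster. Given numbers $s_j$, write $s_S=\sum_{j\in S}s_j$.

\begin{prop}\label{prop:ample}
Let $s_1,\dots,s_n>0$, and let $h_j\geq d+\log(1+s_j)$ be real numbers. Set
\[
m_S=d+\log\big(1+\min(s_S,s_{S'})\big).
\]
Then the class \eqref{eq:class} is ample.
\end{prop}

\begin{proof}
Put $\ell(S)=\log(1+\min(s_S,s_{S'}))$ for every non-empty proper subset $S$, and let
\[
Z=\sum_j(\ell(\{j\})+1)\psi_j-\sum_S(\ell(S)+1)D_S.
\]
The class \eqref{eq:class} is the sum of $(d-2)(\psi-\delta)$, $Z$, and a non-negative combination of the $\psi_j$. So it suffices to show that $Z$ is nef. For each $p\in\Mb_{0,n}$, we represent $Z$ by an effective $\mathbb R$-divisor that misses $p$.

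Given symmetric weights $w_{jk}$, let $\cut(S)=\sum_{j\in S,\,k\notin S}w_{jk}$. The class $\psi_j+\psi_k$ is the sum of the $D_S$ that separate $j$ from $k$. Therefore
\[
\sum_j\cut(\{j\})\,\psi_j=\sum_S\cut(S)\,D_S.
\]
Embed the dual tree of $p$ in the plane. This gives a cyclic order on the legs in which every $S$ with $p\in D_S$ is an interval. It is enough to find weights such that $\frac12\cut(S)\geq\ell(S)+1$ for all $S$, with equality for intervals.

Divide a circle of length $s=\sum s_j$ into arcs $J_j$ of lengths $s_j$, in the chosen cyclic order. We take the sum of three weights:
\[
w'_{jk}=\int_{J_j}\int_{J_k}\frac{dx\,dy}{(1+\mathrm{dist}(x,y))^2},\qquad
w''_{jk}=\frac{2\,|J_j\cap(J_k+s/2)|}{1+s/2},
\]
and $w'''_{jk}$, which is $1$ for neighbors and $0$ otherwise. Let $r=\min(s_S,s_{S'})$. If $S$ is an interval, then the three contributions to $\frac12\cut(S)$ are
\[
\log(1+r)-\frac r{1+s/2},\qquad\frac r{1+s/2},\qquad1,
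\]
and their sum is $\ell(S)+1$.

Suppose $S$ is not an interval. By the Riesz rearrangement inequality on the circle \cite{BT}, arcs minimize the cut among sets of a given measure when the kernel decreases with distance. So the first contribution is at least $\log(1+r)-r/(1+s/2)>\ell(S)-1$. The second is non-negative, and the third is at least $2$.
\end{proof}

\section{Correlation functions from logarithmic growth conditions}\label{sec:con}

Define the \emph{size} of a color by
\[
s(o)=0,\qquad s(\kappa)=e^{h(\kappa)-d}-1\quad(\kappa\neq o).
\]
For $r>0$, we have $h(\lambda)<d+\log(1+r)$ if and only if $s(\lambda)<r$. The set $\Sigma$ of finite sums of sizes meets every bounded interval in a finite set. Let $\Lambda$ be the free abelian group with a basis $\varepsilon_\kappa$ indexed by the non-vacuum colors. The $\Lambda$-grading below is needed only for Theorem \ref{thm:full}.

We will choose a set of \emph{letters}. Each has a non-vacuum color and a degree in $\Lambda$, and there are finitely many of each color. The size and weight of a letter are those of its color. The space of \emph{words} of color $\lambda$ is
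\[
\Fr_\lambda=\bigoplus_\Gamma\big(\cF(\kappa_\Gamma,\lambda^*)^*\big)_{\mathrm{Aut}\,\Gamma}.
\]
Here $\Gamma$ runs over finite multisets of letters, $\kappa_\Gamma$ lists their colors, and $\mathrm{Aut}\,\Gamma$ permutes equal letters. A word in a single summand is called \emph{homogeneous}, and its size $s(x)=s_\Gamma$ and degree are the sums of those of its letters. For a general word, $s(x)$ is the largest size of a component. The subspace $\Fr_\lambda^{\leq R}$ of words of size at most $R$ is finite dimensional. A single letter is a word of its own color only, and the empty multiset gives a word $\vac\in\Fr_o$.

Dualizing the maps $F\mapsto F_{S,\lambda}$ gives two operations on words. First, words $y_j\in\Fr_{\lambda_j}$ can be substituted into $p\in\cF(\lambda_1,\dots,\lambda_k,\lambda^*)^*$ to give $p(y_1,\dots,y_k)\in\Fr_\lambda$. Second, $x\in\Fr_\lambda$ and $y\in\Fr_{\lambda^*}$ have a product $xy\in\Fr_o$, defined by $F\mapsto(x\otimes y)(F_{S,\lambda})$. We have $yx=\pm xy$, with a sign depending only on $\lambda$. By Lemma \ref{lem:coop}, substitution is associative, and we can change the output leg:
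\begin{equation}\label{eq:reroot}
p(x,y_1,\dots,y_k)\,v=x\,v',
\end{equation}
where $v'$ is obtained by substituting $y_1,\dots,y_k,v$ into $p$ and does not depend on $x$. Sizes and degrees add under these operations.

A linear functional $\varphi$ on $\Fr_o$ is the same as a choice of a symmetric admissible block for each multiset of letters. It defines pairings $(x,y)=\varphi(xy)$. By \eqref{eq:reroot}, their radical is closed under substitution. Our goal is to make each $\Fr_\kappa$ finite dimensional modulo the radical.

We proceed in stages indexed by $R\in\Sigma$. At stage $R$, a color $\kappa$ is \emph{closed} if $2s(\kappa)\leq R$. The stage consists of the following data:
\begin{itemize}
\item the letters of all closed colors;
\item a functional $\varphi$ of degree zero on $\Fr_o^{\leq R}$, with $\varphi(\vac)=1$;
\item for each closed $\kappa$, a $\Lambda$-graded subspace $A_\kappa\subseteq\Fr_\kappa^{\leq s(\kappa)}$ that is perfectly paired with $A_{\kappa^*}$.
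\end{itemize}
If $x\in\Fr_\kappa$ with $\kappa$ closed and $s(x)+s(\kappa)\leq R$, let $\pi x\in A_\kappa$ be the unique element such that $(x-\pi x,A_{\kappa^*})=0$.

A \emph{relation of size $r$} is a word $p(x-\pi x,y_1,\dots,y_k)$, where $x\in\Fr_\lambda$ and the $y_j$ are homogeneous, $s(x)>s(\lambda)$, and $s(x)+\sum s(y_j)=r$. Let $N_\kappa$ be the span of the relations of color $\kappa$ and size at most $s(\kappa)$. In these relations $s(x)+s(\lambda)<2s(\kappa)$, so they are defined before $\kappa$ is closed. For every closed $\kappa$, we require
\begin{align}
&\Fr_\kappa^{\leq s(\kappa)}=A_\kappa\oplus N_\kappa,\label{eq:A}\\
&(x,y)=(\pi x,\pi y)\quad\text{if }s(x),s(y)>s(\kappa)\text{ and }s(x)+s(y)\leq R,\label{eq:B}
\end{align}
where $x\in\Fr_\kappa$ and $y\in\Fr_{\kappa^*}$ are homogeneous.

\begin{lem}\label{lem:rad}
At stage $R$, let $\kappa$ be closed and let $y\in\Fr_{\kappa^*}$.
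\begin{enumerate}
\item If $s(y)+s(\kappa)\leq R$, then $(N_\kappa,y)=0$.
\item If $x\in\Fr_\kappa$ is homogeneous, $s(x)>s(\kappa)$, and $s(x)+\max(s(y),s(\kappa))\leq R$, then $(x-\pi x,y)=0$.
\end{enumerate}
\end{lem}

\begin{proof}
We use induction on $s(\kappa)$ and may assume $y$ is homogeneous. By \eqref{eq:reroot}, statement (1) follows from (2) for colors of smaller size.

For (2), if $s(y)>s(\kappa)$, then $(x,y)=(\pi x,\pi y)=(\pi x,y)$ by \eqref{eq:B}. Otherwise $y\in A_{\kappa^*}\oplus N_{\kappa^*}$ by \eqref{eq:A}. The word $x-\pi x$ is orthogonal to $A_{\kappa^*}$ by definition and to $N_{\kappa^*}$ by (1).
\end{proof}

\begin{thm}\label{thm:con}
There is a sequence of stages, each extending the previous one, with the following additional properties for $\kappa\neq o$.
\begin{enumerate}
\item $A_\kappa$ contains a letter $b_\kappa$ of degree $\varepsilon_\kappa$.
\item Consider the words in $\Fr_{\kappa^*}^{\leq s(\kappa)}$ whose letters have weight less than $h(\kappa)$. Every linear functional on these words that vanishes on $N_{\kappa^*}$ equals $(u,\cdot)$ for some $u\in A_\kappa$.
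\end{enumerate}
\end{thm}

\begin{proof}
At stage $0$ there are no letters, and $A_o=\CC\vac$. Let $R>0$, and suppose we have constructed the preceding stage $R^-$.

\emph{Step 1: extending $\varphi$.} Let $\Gamma$ be a multiset of $n$ existing letters with $s_\Gamma=R$. We must choose a block $F\in\cF(\kappa_\Gamma)$. Condition \eqref{eq:B} says that
\begin{equation}\label{eq:presc}
(x\otimes y)(F_{S,\lambda})=(\pi x,\pi y)\qquad\text{when }s(\lambda)<\min(s_S,s_{S'}),
\end{equation}
for words $x$ on $S$ and $y$ on $S'$. The right side is defined at stage $R^-$. If $S$ or $S'$ is a single letter, there are no such words. So for $n\leq3$ there is no condition, and we take $F=0$.

For $n\geq4$, we check that the data \eqref{eq:presc} are compatible. Two divisors that meet can be written as $D_S$ and $D_T$ with $S\cap T=\emptyset$. Consider a word $p(x,y,z)$ of color $o$, where $x\in\Fr_\lambda$ is a word on $S$, $y\in\Fr_\mu$ is a word on $T$, and $z$ lists the other letters. Assume $\lambda$ and $\mu$ are in the prescribed ranges. Write the word as $xv$. The prescription along $D_S$ gives it the value
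\[
(\pi x,\pi v)=(\pi x,v)=\varphi\big(p(\pi x,y,z)\big).
\]
The last word has size at most $R^-$, and $s(y)+s(\mu)\leq R^-$. So by \eqref{eq:reroot} and Lemma \ref{lem:rad}(2), this value equals $\varphi(p(\pi x,\pi y,z))$. By symmetry, the prescription along $D_T$ gives the same value.

Theorem \ref{thm:ext} and Proposition \ref{prop:ample} now provide $F$, which we average over $\mathrm{Aut}\,\Gamma$. If $\Gamma$ has non-zero degree, the prescribed data vanish and we take $F=0$.

\emph{Step 2: closing colors.} Suppose $R=2s(\kappa)$ for the colors $\kappa$ of some weight. Call the existing letters and words \emph{old}. For each such $\kappa$, choose a $\Lambda$-graded complement $E_\kappa$ to $N_\kappa$ in the old space $\Fr_\kappa^{\leq s(\kappa)}$. Add the following new letters:
\begin{itemize}
\item a $\Lambda$-homogeneous basis of $E_\kappa^*$, with color $\kappa^*$;
\item a letter $b_\kappa$ of color $\kappa$ and degree $\varepsilon_\kappa$;
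\item a letter $\hat b_\kappa$ of color $\kappa^*$ and degree $-\varepsilon_\kappa$.
\end{itemize}

A homogeneous word in $\Fr_o^{\leq R}$ that contains a new letter $g$ has the form $gy$ with $s(y)\leq s(\kappa)$. So $y$ is either old or a multiple of a new letter. For $g\in E_\kappa^*$ and old $y$, set $(g,y)=g(y)$, where $g$ is extended by zero on $N_\kappa$. Set $(b_\kappa,\hat b_\kappa)=1$. Let $\varphi$ vanish on all other words of this kind.

Let $A_\kappa$ be spanned by $E_\kappa$ and the new letters of color $\kappa$. The pairing of $A_\kappa$ with $A_{\kappa^*}$ is perfect, because $E_\kappa^*$ pairs perfectly with $E_\kappa$ and trivially with all new letters. No new letter occurs in a relation of size at most $s(\kappa)$. So \eqref{eq:A} holds, as do properties (1) and (2).

It remains to check \eqref{eq:B} for $x\in\Fr_\lambda$ and $y\in\Fr_{\lambda^*}$ when, say, $y$ contains a new letter $g$. Then $s(\lambda)<s(x)\leq s(\kappa)$, so $x$ is old. By \eqref{eq:reroot}, $(x-\pi x,y)$ is the pairing of $g$ with a relation of size at most $s(\kappa)$, which is zero. Thus $(x,y)=(\pi x,y)=(\pi x,\pi y)$.
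\end{proof}

We now pass to the union of all stages. By Lemma \ref{lem:rad} and \eqref{eq:A}, $x-\pi x$ lies in the radical for every word $x$. Moreover,
\begin{equation}\label{eq:small}
x-\pi x\in N_\kappa\qquad\text{for }x\in\Fr_\kappa^{\leq s(\kappa)}.
\end{equation}
For $a_j\in A_{\kappa_j}$, define $\Phi(a_1,\dots,a_n)\in\cF(\kappa_1,\dots,\kappa_n)$ by $p(\Phi)=\varphi(p(a_1,\dots,a_n))$. These blocks are equivariant under permutations, and inserting $\vac\in A_o$ does not change them. Since $(x,y)=(\pi x,\pi y)$ for all words, they factorize in every channel:
\begin{equation}\label{eq:fact}
\Phi(a_1,\dots,a_n)_{S,\lambda}=\sum_\alpha\Phi(a_S,e^\alpha)\otimes\Phi(e_\alpha,a_{S'}),
\end{equation}
where $\{e_\alpha\}$ and $\{e^\alpha\}$ are dual bases of $A_\lambda$ and $A_{\lambda^*}$.

\section{Results for vertex operator algebras}\label{sec:voa}

\subsection{General theorems}

Set
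\[
M_i=\bigoplus_{\kappa\text{ of type }i}A_\kappa\otimes L_\kappa,\qquad V=M_0.
\]
These spaces are non-zero and $\Lambda$-graded, and their weight spaces are finite dimensional. All weights are positive except that of $\vac$, and $V$ agrees with $L_o$ in weights at most $d$.

The Ward identities extend $\Phi$ to all vectors in the $M_i$. We write $\Phi_f$ for its value on a flat section $f$ of $\cB$. The two-point functions pair $M_i$ perfectly with $M_{i^*}$. For $\gamma\in\Hom(X_i\otimes X_j,X_k)$, define $\cY_\gamma$ by letting $\langle v',\cY_\gamma(v_1,z)v_2\rangle$ be the three-point function $\Phi_\gamma(v',v_1,v_2)$ at $(\infty,z,0)$.

\begin{prop}\label{prop:voa}
$V$ is a vertex operator algebra of central charge $c$, each $M_i$ is a $V$-module with contragredient $M_{i^*}$, and the $\cY_\gamma$ are intertwining operators. All their products and iterates converge absolutely in the usual domains to the functions $\Phi_f$.
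\end{prop}

\begin{proof}
This is the standard passage from correlation functions to operators \cite{GG,Hu1}. Equations \eqref{eq:exp} and \eqref{eq:fact} express the expansion of $\Phi$ in any channel as a sum over dual bases of the $M_k$. This remains true for descendants, because both sides satisfy the Ward identities. Hence each product or iterate of operators $\cY_\gamma$ is the Laurent expansion, in fractional powers, of a function $\Phi_f$ that is multivalued and holomorphic on the whole configuration space. So it converges absolutely to that function.

Suppose one leg of a four-point function carries a vector of $V$. Since $\cB$ does not depend on that leg, the function is single valued in its position. It is moderate, and so it is rational in that position. Its three expansions give the Jacobi identities for $V$, the $M_i$, and the $\cY_\gamma$, as in \cite{FHL}. The vacuum axioms hold because $\vac$ can be deleted. The Virasoro and derivative axioms, with conformal vector $L_{-2}\vac$, are Ward identities. M\"obius invariance of the three-point functions identifies $M_i'$ with $M_{i^*}$.
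\end{proof}

\begin{lem}\label{lem:simple}
The $M_i$ are simple and pairwise non-isomorphic, and $\gamma\mapsto\cY_\gamma$ is injective.
\end{lem}

\begin{proof}
Let $a\in M_i$ and $b\in M_j$ be non-zero, and choose $a',b'$ with $\langle a',a\rangle\langle b',b\rangle\neq0$. Near the channel that joins $a$ with $b$, the flat sections for $\Phi(b',a',a,b)$ are the elements $f\in\End(X_i\otimes X_j)$. Continue $f$ to the channel that joins $a$ with $a'$. Its component in the summand $k=0$ is a non-zero multiple of $\mathrm{tr}\,f$. The term with exponent zero in this channel is therefore a non-zero multiple of $\mathrm{tr}\,f$ times a product of two non-zero two-point functions. Thus $\Phi_f\neq0$ whenever $\mathrm{tr}\,f\neq0$.

If $\cY_\gamma=0$, then $\Phi_f=0$ for $f=\gamma^\dagger\gamma$, and so $\gamma=0$.

Suppose $W$ is a non-zero proper submodule of $M_i$. Take non-zero $a\in W$ and $b\in W^\perp\subseteq M_{i^*}$. Then $\Phi(v,a,b)=0$ for all $v\in V$. So $\Phi_f=0$ for the projection $f$ of $X_i\otimes X_{i^*}$ onto $\vac$. This is impossible, since $\mathrm{tr}\,f=1$.

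Finally, let $g:M_i\to M_k$ be an isomorphism with inverse transpose $g'$. With the same $f$, the function $\Phi_f(b',a',a,b)$ is proportional to $\Phi_{f'}(b',a',ga,g'b)$, where $f'$ also passes through $\vac$. The first function has a term with exponent zero in the channel joining $a$ with $a'$. The second can have such a term only if $k=i$.
\end{proof}

We next show that there are no other intertwining operators among the $M_i$. The idea is to use Theorem \ref{thm:con}(2) to find a field of very large weight with prescribed operator products, and to apply the residue theorem to it.

Fix non-zero types $i_1,i_2,i_3$ and an element $q\in\Lambda$. Choose distinct colors $\kappa_r=(h_r,i_r)$ outside the support of $q$, with $h_2>h_3$. Let $x_r=b_{\kappa_r}$, and write $s_r$ and $\varepsilon_r$ for its size and degree. For integers $k\geq3h_2+2$ and $l$ much larger than $k$, set
\[
m_1=h_1+k,\qquad m_2=h_2+l,\qquad m_3=h_3+l,\qquad D=2l+k-2.
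\]
Then for $r=1,2,3$,
\begin{equation}\label{eq:ineq}
D\geq2m_r+h_r,\qquad m_r\geq d+\log(1+s_1+s_2+s_3).
\end{equation}
Let $\upsilon$ be the color $(D,0)$. For $u\in A_\upsilon$ and $\lambda$ of type $i_r$, let $[u,x_r]_\lambda\in A_\lambda$ be the coefficient of $y^{h(\lambda)-D-h_r}$ in the $A_\lambda$-component of $Y(u,y)x_r$. There is a basis vector $p_\lambda$ of the line $\cF(\kappa_r,\lambda^*,\upsilon)^*$ such that
\[
([u,x_r]_\lambda,v)=(u,p_\lambda(x_r,v))\qquad\text{for }v\in\Fr_{\lambda^*}.
\]

For an intertwining operator $\cY$ of type $\binom{M_{i_3}'}{M_{i_2}\,M_{i_1}}$, put $\beta(v)=\langle x_3,\cY(x_2,1)v\rangle$. We call $\beta$ \emph{standard} if $\cY=\cY_\gamma$ for some $\gamma$. The Jacobi identity shows that $\beta(Y(u,y)x_1)$ is the expansion of a rational function $Q(y)$ with poles only at $0,1,\infty$. Near $0$,
\[
Q(y)=\sum_\lambda\beta([u,x_1]_\lambda)\,y^{h(\lambda)-D-h_1}\,\mathcal V_{h(\lambda)}(y),
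\]
where $\mathcal V_h(y)=1+O(y)$ is the Virasoro four-point block. Suppose that
\begin{equation}\label{eq:reg}
[u,x_r]_\lambda=0\qquad\text{for }r=2,3\text{ and }h(\lambda)<m_r.
\end{equation}
Then $Q=O((1-y)^{l-D})$ at $1$ and $Q=O(y^{-D-l})$ at $\infty$. So $y^{2l-2}(1-y)^{D-l}Q(y)\,dy$ has no pole other than $0$, and its residue there vanishes. That is,
\begin{equation}\label{eq:res}
\sum_{h(\lambda)<m_1}\rho_\lambda\,\beta([u,x_1]_\lambda)=0,
\end{equation}
where $\rho_\lambda$ is the coefficient of $y^{m_1-1-h(\lambda)}$ in $(1-y)^{D-l}\mathcal V_{h(\lambda)}(y)$.

\begin{lem}\label{lem:rho}
For fixed $k$ and sufficiently large $l$, all the $\rho_\lambda$ are non-zero.
\end{lem}

\begin{proof}
Let $h=h(\lambda)$ and $n=m_1-1-h$. The number $\rho_\lambda$ is the value at $c$ of a rational function over $\QQ$. Since $c$ is transcendental, it suffices to show that the limit of this function as $c\to\infty$ is non-zero. In this limit, $\mathcal V_h$ becomes ${}_2F_1(h+D-h_1,h+h_2-h_3;2h;y)$ \cite{Za}. Since $D-l=D/2+O(1)$, the limit of $\rho_\lambda$ is $D^n(P_n+O(1/D))$, where
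\[
\sum_nP_nx^n=e^{-x/2}\,{}_1F_1(h+h_2-h_3;2h;x).
\]
Kummer's equation gives
\[
(n+1)(n+2h)P_{n+1}=(h_2-h_3)P_n+\tfrac14P_{n-1},
\]
with $P_{-1}=0$ and $P_0=1$. Since $h_2>h_3$, every $P_n$ is positive.
\end{proof}

\begin{lem}\label{lem:u}
For each $\lambda$ of type $i_1$ with $h(\lambda)<m_1$, let $\xi_\lambda\in A_\lambda$ have degree $q-\varepsilon_2-\varepsilon_3$. Suppose $\sum\rho_\lambda\beta(\xi_\lambda)=0$ for every standard $\beta$. Then some $u\in A_\upsilon$ satisfies \eqref{eq:reg} and has $[u,x_1]_\lambda=\xi_\lambda$ for $h(\lambda)<m_1$.
\end{lem}

\begin{proof}
Put $\xi_{1,\lambda}=\xi_\lambda$ and $\xi_{2,\lambda}=\xi_{3,\lambda}=0$. We construct a functional $u$ on the words of color $\upsilon$ and size at most $s(\upsilon)$, in letters of weight less than $D$, such that:
\begin{enumerate}
\item[(i)] $u$ vanishes on relations of size at most $s(\upsilon)$;
\item[(ii)] $u(p_\lambda(x_r,v))=(\xi_{r,\lambda},v)$ whenever $h(\lambda)<m_r$ and $s_r+s(v)\leq s(\upsilon)$.
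\end{enumerate}
By \eqref{eq:ineq}, condition (ii) applies to all $v\in A_{\lambda^*}$. So Theorem \ref{thm:con}(2) will finish the proof.

The functional $u$ consists of blocks $U_\Gamma\in\cF(\kappa_\Gamma,\upsilon)$, whose last leg we call $*$. We choose them by induction on $s_\Gamma$, averaging over $\mathrm{Aut}\,\Gamma$ as before. If $\Gamma$ does not have degree $\varepsilon_1+\varepsilon_2+\varepsilon_3-q$, all prescribed data vanish and we take $U_\Gamma=0$. So assume $\Gamma$ has this degree. Then $\Gamma$ can consist only of copies of the $x_r$ just when $q=0$ and $\Gamma=\{x_1,x_2,x_3\}$.

If $|\Gamma|\leq1$, there are no non-zero blocks. If $|\Gamma|=2$, then (i) is vacuous and at most one letter is an $x_r$. We define $U_\Gamma$ by (ii) if it applies, and we take $U_\Gamma=0$ otherwise.

Let $|\Gamma|\geq3$, and index the boundary divisors by their sides $T\subset\Gamma$. Condition (i) prescribes the coefficients along $D_T$ with weight less than $d+\log(1+s_T)$: a subword $v$ on $T$ must be replaceable by $\pi v$. If $T$ is the complement of a copy of $x_r$, then (ii) also prescribes the coefficients with weight less than $m_r$. Where both apply they agree, by induction, since $(\xi_{r,\lambda},\pi v)=(\xi_{r,\lambda},v)$.

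We check compatibility. By \eqref{eq:small} and induction, we may replace any subword $v\in\Fr_\mu$ by $\pi v$, provided that $\max(s(v),s(\mu))$ plus the size of the other letters is less than $s_\Gamma$. There are three cases.
\begin{itemize}
\item For disjoint $T$ and $\tilde T$, both prescriptions (i) give the value of $u$ on the word with both subwords replaced.
\item For $T\subset\tilde T$, let the subwords be $v$ and $\tilde v=p(v,z)$. Prescription (i) for $T$ replaces $\tilde v$ by $p(\pi v,z)$. This can then be replaced by $\pi p(\pi v,z)=\pi\tilde v$, which is prescription (i) for $\tilde T$.
\item A divisor $D_{\tilde T}$ to which (ii) applies meets only divisors $D_T$ with $T\subset\tilde T$. By induction, both prescriptions give $(\xi_{r,\lambda},p(\pi v,z))=(\xi_{r,\lambda},\tilde v)$.
\end{itemize}

Next we check ampleness. Apply Proposition \ref{prop:ample}, giving the leg $*$ the size $s_\Gamma$ and the weight $h_*=d+\log(1+s_\Gamma)\leq D$. The class \eqref{eq:class} for our problem is the resulting ample class plus
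\begin{equation}\label{eq:extra}
(D-h_*)\psi_*-\sum_j\nu_jD_{\{j,*\}}.
\end{equation}
Here $j$ runs over the copies of the $x_r$ in $\Gamma$, and $\nu_j=\max(0,m_r-d-\log(1+s_\Gamma-s_r))$. Since $1+s_\Gamma\leq(1+s_\Gamma-s_r)(1+s_r)$, \eqref{eq:ineq} gives $D-h_*\geq2\nu_j$. So \eqref{eq:extra} is a non-negative combination of $\psi_*$ and classes $2\psi_*-\sum_{j\in J}D_{\{j,*\}}$, where $J$ is a set of copies of the $x_r$.

Let $e=|\Gamma|-2$. By \cite{Ka}, $\psi_*$ defines a morphism to $\PP^e$ that factors through the blow-up of $|\Gamma|$ points in linear general position. The exceptional divisors pull back to the $D_{\{j,*\}}$. Any set of at most $2e$ points in linear general position is cut out by quadrics \cite[Theorem 1.4]{Ha}. So $2\psi_*-\sum_{j\in J}D_{\{j,*\}}$ is nef if $|J|\leq2e$. This inequality holds unless $|\Gamma|=|J|=3$. Thus Theorem \ref{thm:ext} provides $U_\Gamma$ in every case except $\Gamma=\{x_1,x_2,x_3\}$.

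In that case, \eqref{eq:ineq} shows that (ii) includes (i). The local system does not depend on the leg $*$. So for each standard $\beta$, depending linearly on $\gamma$, we need a rational function $Q$ with poles only at $0,1,\infty$. It must satisfy the bounds above at $1$ and $\infty$, and at $0$ it must equal
\[
\sum\beta(\xi_\lambda)\,y^{h(\lambda)-D-h_1}\mathcal V_{h(\lambda)}(y)+O(y^{m_1-D-h_1}).
\]
This prescribes the principal part of a differential $y^{2l-2}(1-y)^{D-l}Q\,dy$ with a single pole. Such a differential exists exactly when its residue $\sum\rho_\lambda\beta(\xi_\lambda)$ is zero, which is our hypothesis.
\end{proof}

\begin{thm}\label{thm:full}
Every intertwining operator among the modules $M_i$ equals $\cY_\gamma$ for a unique $\gamma$.
\end{thm}

\begin{proof}
Uniqueness is part of Lemma \ref{lem:simple}. Suppose one of the three modules is $V$. By the symmetries of intertwining operators \cite{FHL}, the space of intertwining operators is then some $\Hom_V(M_j,M_k)$, and Lemma \ref{lem:simple} applies. So let $\cY$ have type $\binom{M_{i_3}'}{M_{i_2}\,M_{i_1}}$ with all $i_r\neq0$.

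The $\Lambda$-homogeneous components of $\cY$ are intertwining operators, and each $\cY_\gamma$ has degree zero. So we may assume that the matrix coefficients of $\cY$ vanish unless the degrees of the three vectors sum to a fixed $q\in\Lambda$. We must show that $\cY=\cY_\gamma$, with $\gamma=0$ if $q\neq0$. Choose the $x_r$ as above, and let $\beta$ be the functional associated to $\cY$.

Fix $k$, and take $l$ as in Lemma \ref{lem:rho}. By Lemma \ref{lem:u} and \eqref{eq:res}, the functional $\xi\mapsto\sum\rho_\lambda\beta(\xi_\lambda)$ vanishes wherever all the corresponding standard functionals vanish. It is therefore one of them, and it is zero if $q\neq0$. Since the $\rho_\lambda$ are non-zero, $\beta$ agrees with a standard functional on every $A_\lambda$ with $h(\lambda)<m_1$.

As $k$ grows, the possible $\gamma$ form a decreasing chain of non-empty affine subspaces of a finite-dimensional space. So a single $\gamma$ works for all $\lambda$. By the Ward identities,
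\[
\langle x_3,(\cY-\cY_\gamma)(x_2,z)v\rangle=0\qquad\text{for all }v\in M_{i_1}.
\]
Thus the adjoint of $\cY-\cY_\gamma$ vanishes on the pair $(x_2,x_3)$. An intertwining operator with simple source modules that vanishes on one pair of non-zero vectors is zero \cite[Proposition 11.9]{DL}. Hence $\cY=\cY_\gamma$.
\end{proof}

We can now prove the main theorem.

\begin{thm}\label{thm:main}
Let $\cC$ be a unitary ribbon fusion category and let $c\in\CC$. Then there are a vertex operator algebra $V$ and a category $\cM\simeq\cC$ of $V$-modules as in Theorem \ref{thm:intro}. If $c$ is transcendental, $V$ can be chosen to agree with its Virasoro subalgebra up to any given weight.
\end{thm}

\begin{proof}
First let $c$ be transcendental. By Proposition \ref{prop:voa} and Lemma \ref{lem:simple}, $V$ is simple and self-contragredient, and $\cM$ is semisimple and closed under contragredients. The last assertion of the theorem holds because $d$ is arbitrary.

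By Theorem \ref{thm:full}, the space of intertwining operators of type $\binom{M_k}{M_i\,M_j}$ is $\Hom(X_i\otimes X_j,X_k)$. These spaces are finite dimensional, so $P(z)$-tensor products exist in $\cM$. By Proposition \ref{prop:voa}, all products and iterates of intertwining operators converge. Each product is an iterate and conversely, since both are expansions of the functions $\Phi_f$. These are the convergence and expansion conditions under which \cite{HLZ} constructs a braided tensor structure on $\cM$.

The associativity isomorphisms of that structure are characterized by the equality of products and iterates. Its braiding and twist are given by analytic continuation. Under $\gamma\mapsto\cY_\gamma$, these become the sewing isomorphisms and monodromy of $\cB$. Thus $X_i\mapsto M_i$ is a ribbon equivalence.

For general $c$, write $c=c_1+c_2$ with $c_1$ and $c_2$ transcendental. Construct $V$ with central charge $c_1$. Then tensor $V$ and the $M_i$ with the simple Virasoro vertex operator algebra of central charge $c_2$. The Ward identities determine a Virasoro block on three vacuum modules up to a scalar. So the new intertwining operators are exactly the old ones tensored with the Virasoro vertex operator, and the ribbon category is unchanged.
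\end{proof}

\subsection{Examples}

\begin{exam}
Theorem \ref{thm:main} applies to every unitary modular tensor category. This includes the Drinfeld centers of the fusion categories of the Asaeda--Haagerup and extended Haagerup subfactors \cite{AH,BMPS}, for which we know of no earlier realization by a vertex operator algebra. The class of unitary modular categories is also closed under reversing the braiding, gauging, and passing to modular subcategories, so all the resulting categories are realized as well.
\end{exam}

Drinfeld centers also let us realize fusion categories that have no braiding.

\begin{cor}\label{cor:fusion}
Let $\cD$ be a unitary fusion category, and let $V$ and $\cM$ realize its Drinfeld center. There is a simple vertex operator algebra $A\in\cM$, containing $V$ and with the same conformal vector, such that $\cD$ is tensor equivalent to the category of not necessarily local $A$-modules in $\cM$.
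\end{cor}

\begin{proof}
The center $\mathcal Z(\cD)$ is a unitary modular category. Apply the right adjoint of the forgetful functor $\mathcal Z(\cD)\to\cD$ to $\vac$. This gives a connected \'etale algebra with trivial twist, whose module category in $\mathcal Z(\cD)$ is tensor equivalent to $\cD$ \cite{DMNO}. By \cite{HKL}, its image $A$ in $\cM$ is a vertex operator algebra extending $V$. It is simple because it is the unit object of the fusion category $\cD$.
\end{proof}

\end{document}
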